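\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\varepsilon}
\def\cP{\mathcal{P}}
\def\cL{\mathcal{L}}
\def\dv{\operatorname{div}}
\def\bu{\mathbf{u}}
\def\bw{\mathbf{w}}
\numberwithin{equation}{section}

\begin{document}

\title{Uniform Observability and Null Controllability\\ in Parabolic Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Carleman estimates, up to the boundary and uniform in $\e$, for scalar parabolic operators with bounded measurable coefficients that oscillate periodically in space and time at scale $\e$. As a consequence, solutions can be steered from any open set, at a cost independent of $\e$, to a state of size $\exp(-cT/\e^2)$. This size is optimal. For time-independent symmetric coefficients we obtain the Lebeau--Robbiano spectral inequality in the optimal range of frequencies. We also obtain exact null controllability at uniformly bounded cost for smooth isotropic conductivities in every dimension, and for all smooth symmetric conductivities in the plane.
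\end{abstract}

\section{Introduction}

Can heat flow in a finely periodic medium be observed and controlled from a fixed open set, at a cost that stays bounded as the period tends to zero? We study this question for the operators
\begin{equation}\label{operator}
\cP_\e=\rho(x/\e)\,\partial_t+\cL_\e,\qquad
\cL_\e=-\dv\big(A(x/\e,t/\e^2)\nabla\big),
\end{equation}
acting on scalar functions of $(x,t)\in\R^d\times\R$, $d\ge2$. The $d\times d$ matrix $A(y,s)$ and the density $\rho(y)$ are real and measurable. They satisfy, for some $\mu\in(0,1]$,
\begin{equation}\label{ellipticity}
\mu|\xi|^2\le A\xi\cdot\xi,\qquad |A\xi|\le\mu^{-1}|\xi|\quad(\xi\in\R^d),\qquad \mu\le\rho\le\mu^{-1},
\end{equation}
and
\begin{equation}\label{periodicity}
A\text{ is }\Z^{d+1}\text{-periodic},\qquad \rho\text{ is }\Z^d\text{-periodic}.
\end{equation}
Unless stated otherwise, neither symmetry nor continuity is assumed.

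Let $\Omega\subset\R^d$ be a bounded connected open set, $\omega\subset\Omega$ a nonempty open set, and $\omega_T=\omega\times(0,T)$. We consider the problem
\begin{equation}\label{IBVP}
\left\{\begin{aligned}
\cP_\e u_\e&=f&\quad&\text{in }\Omega\times(0,T),\\
u_\e&=h&&\text{on }\Omega\times\{t=0\},
\end{aligned}\right.
\end{equation}
where $h\in L^2(\Omega)$, with either the Dirichlet or the Neumann condition,
\begin{equation}\label{BC}
u_\e=0\qquad\text{or}\qquad \frac{\partial u_\e}{\partial\nu_\e}=0\qquad\text{on }\partial\Omega\times(0,T).
\end{equation}
Here $\partial/\partial\nu_\e$ is the conormal derivative. Put $V=H^1_0(\Omega)$ in the first case and $V=H^1(\Omega)$ in the second. Solutions are weak solutions in $L^2(0,T;V)\cap C([0,T];L^2(\Omega))$. Our three main theorems hold for both boundary conditions.

\begin{thm}\label{main-1}
Assume \eqref{ellipticity} and \eqref{periodicity}, and let $\Omega$ be $C^{1,1}$. There exist $C,c>0$, depending only on $d$, $\mu$, $\Omega$ and $\omega$, such that the following hold for $T>0$ and $0<\e\le c\min(T,1)$.
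\begin{enumerate}
\item[\rm(i)] If $f=0$, then
\begin{equation}\label{observability}
\|u_\e(\cdot,T)\|_{L^2(\Omega)}\le Ce^{C/T}\|u_\e\|_{L^2(\omega_T)}+Ce^{-cT/\e^2}\|h\|_{L^2(\Omega)}.
\end{equation}
\item[\rm(ii)] For every $h\in L^2(\Omega)$ there is a control $f$, vanishing outside $\omega_T$, such that
\begin{equation}\label{control}
\|f\|_{L^2(\omega_T)}\le Ce^{C/T}\|h\|_{L^2(\Omega)},\qquad
\|u_\e(\cdot,T)\|_{L^2(\Omega)}\le Ce^{-cT/\e^2}\|h\|_{L^2(\Omega)}.
\end{equation}
\end{enumerate}
\end{thm}

Suppose next that $A=A(y)$ is symmetric and independent of time. Then $H_\e=\rho(x/\e)^{-1}\cL_\e$, with form domain $V$, is self-adjoint in $L^2(\Omega,\rho(x/\e)dx)$. Let $E_\e(\Lambda)$ be the span of its eigenfunctions with eigenvalues at most $\Lambda$.

\begin{thm}\label{main-2}
In addition to the hypotheses of Theorem \ref{main-1}, let $A$ be symmetric and independent of time. If $1\le\Lambda\le c\,\e^{-2}$, then
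\begin{equation}\label{spectral}
\|u\|_{L^2(\Omega)}\le Ce^{C\sqrt\Lambda}\|u\|_{L^2(\omega)}\qquad\text{for all }u\in E_\e(\Lambda),
\end{equation}
where $C,c>0$ depend only on $d$, $\mu$, $\Omega$ and $\omega$.
\end{thm}

\begin{thm}\label{main-3}
In addition to the hypotheses of Theorem \ref{main-2}, let $A$ and $\Omega$ be $C^\infty$. Suppose that either $A(y)=a(y)I$ for a scalar function $a$, or $d=2$. Then there exist $C,\e_0>0$, depending only on $\mu$, $A$, $\Omega$ and $\omega$, with the following property. For $T>0$, $0<\e\le\e_0$ and $h\in L^2(\Omega)$, there is a control $f$, vanishing outside $\omega_T$, such that
\begin{equation}\label{null}
u_\e(\cdot,T)=0\qquad\text{and}\qquad\|f\|_{L^2(\omega_T)}\le Ce^{C/T^3}\|h\|_{L^2(\Omega)}.
\end{equation}
\end{thm}

\begin{remark}\label{remark-sharp}
For $d\ge3$, Theorems \ref{main-1} and \ref{main-2} are optimal apart from the values of $C$ and $c$. Assume that $\Omega\setminus\overline\omega\ne\emptyset$. The factors $e^{C/T}$ and $e^{C\sqrt\Lambda}$ are needed already for the Laplacian \cite{Miller-2004,JL}. Moreover, Filonov \cite{Filonov} constructed for $d\ge3$ a H\"older continuous, symmetric, elliptic matrix $A$ and a compactly supported $w\ne0$ with $-\dv(A\nabla w)=\lambda w$, $\lambda>0$. We may assume that $w$ is supported in the open unit cube, and extend $A$ periodically from this cube. Take $\rho=1$. For small $\e$ and a suitable $z\in\Z^d$, the function
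$$
e^{-\lambda t/\e^2}w(x/\e-z)
$$
is a solution that vanishes on $\omega$ and near $\partial\Omega$. Thus the last term in \eqref{observability} and the restriction $\Lambda\le c\e^{-2}$ cannot be improved, and \eqref{null} is false without some smoothness of $A$.

We do not decide whether \eqref{null} holds for smooth anisotropic $A$ when $d\ge3$, or for smooth time-dependent $A$. Theorem \ref{main-1} reduces this to a much cruder bound. Indeed, if $\mathcal K_\e(T)$ is the best constant in $\|u_\e(\cdot,T)\|_{L^2(\Omega)}\le\mathcal K_\e(T)\|u_\e\|_{L^2(\omega_T)}$ for $f=0$, then \eqref{observability} on $(T,2T)$ gives
$$
\mathcal K_\e(2T)\le Ce^{C/T}+Ce^{-cT/\e^2}\mathcal K_\e(T).
$$
\end{remark}

\begin{remark}\label{remark-rate}
The controls may be chosen within $O(\e)$ of a control for the homogenized equation. Let $\rho=1$, $V=H^1_0(\Omega)$ and $h\in V$. Suppose that $f_0\in L^2(\omega_{T_0})$ brings the homogenized solution $u_0$ to rest at a time $T_0<T$. Extend $f_0$ by zero, and put $M=\|f_0\|_{L^2}+\|h\|_{H^1}$. Geng and Shen \cite[Theorem 1.1 and Remark 1.3]{GS} proved that the solution of \eqref{IBVP} with $f=f_0$ satisfies
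\begin{equation}\label{GS-rate}
\|u_\e-u_0\|_{L^2(\Omega\times(0,T))}\le C\e M.
\end{equation}
Since the $L^2$ norm of $u_\e$ decreases after $T_0$, it is at most $C\e M$ at time $(T_0+T)/2$. Apply Theorem \ref{main-1} on the remaining interval. This produces controls $f_\e$ with
$$
\|f_\e-f_0\|_{L^2(\omega_T)}\le C\e M,\qquad\|u_\e(\cdot,T)\|_{L^2(\Omega)}\le Ce^{-c/\e^2}M,
$$
where the constants now depend also on $T_0$ and $T$. In the setting of Theorem \ref{main-3} one can achieve $u_\e(\cdot,T)=0$.
\end{remark}

Null controllability of a fixed parabolic equation with smooth coefficients is due to Lebeau and Robbiano \cite{LR} and to Fursikov and Imanuvilov \cite{FI}; for the inequality \eqref{spectral} in that setting see \cite{JL}. The constants in these results depend on derivatives of the coefficients and blow up as $\e\to0$. Control in rapidly oscillating media goes back to Lions \cite{Lions}, and was an early application of uniform estimates in homogenization \cite{AL}. Approximate controllability with a fixed tolerance is uniform in $\e$ \cite{Zuazua-1994}. L\'opez and Zuazua \cite{LZ} proved uniform null controllability for an oscillating periodic density in one space dimension, where periodicity was later shown to be unnecessary \cite{AE}. As far as we know, the problem has remained open for $d\ge2$, even for smooth isotropic conductivities; see \cite{Zuazua-2007} for background. For low frequencies of the wave equation, controlled from the boundary, see \cite{LS}.

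The closest results in higher dimensions concern unique continuation in the interior. Kenig and Zhu \cite{KZ} proved a three-ball inequality for periodic elliptic equations with an error algebraic in $\e$, and Zhang \cite{Zhang} obtained a parabolic analogue. Doubling properties in parabolic homogenization are studied in \cite{Chen}. Armstrong, Kuusi and Smart \cite{AKS} used large-scale analyticity to obtain an elliptic three-ball inequality with an exponentially small error. Theorem \ref{main-1} requires exponential accuracy for time-dependent coefficients and up to a curved boundary. There, two-scale expansions are disturbed by boundary layers, and an error such as \eqref{GS-rate} is far too large.

The proofs rest on a Carleman estimate for $\cP_\e$ (Theorem \ref{thm-global}), which holds for all values of the large parameter $\tau$ up to $c/\e$. It is obtained in three steps. First, we do not approximate $u_\e$ at all. We show that its averages over the period cells satisfy an \emph{exact} convolution equation. The kernel decays exponentially, and its second moments are given by the homogenized matrix. Second, we compute the commutator of the conjugated convolution operator with its adjoint. The leading term has a good sign, and the other terms are controlled by the inequalities of Caccioppoli and Poincar\'e, which need no smoothness. Third, we cut the solution off at distance $1/\tau$ from $\partial\Omega$ and make the weight strongly convex in that layer. The energy identity then absorbs the cut-off error, so no boundary correctors are needed.

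Several ingredients have precedents. Penalization by block averages was used by Ba{\l}aban \cite{Balaban}, and related exponentially decaying functions appear in numerical homogenization \cite{MP}. The comparison of a conjugated operator with its adjoint is classical \cite{Hormander}. For finite difference schemes, Carleman estimates with $\tau$ limited by the mesh size, and observability with a remainder, were developed in \cite{BHL,BL}. Local convexification of weights is used in \cite{KT}, and the telescoping argument of Section 5 is that of Miller \cite{Miller-2010}. The separate treatment of low and high frequencies in Theorem \ref{main-3} follows the plan of \cite{LZ}.

We write $A^\e(x,t)=A(x/\e,t/\e^2)$ and $\rho^\e(x)=\rho(x/\e)$. Points of $\R^{d+1}$ are denoted by $X=(x,t)$, and $n'\in\Z^d$ is the spatial part of $n\in\Z^{d+1}$. The cells are $Y=[0,1)^{d+1}$ and $Y_n=n+Y$. In Sections 2 and 3 constants depend only on $d$ and $\mu$, and unmarked integrals and norms are over $\R^{d+1}$. Later they may depend also on $\Omega$ and $\omega$. We often test an equation for $u$ with $wu$, where $w(x,t)$ is bounded and Lipschitz. Since $\rho$ is independent of time, the time derivative then contributes $-\frac12\int\rho^\e u^2\,\partial_tw$.

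\section{Correctors and cell averages}

In this section $\e=1$. Let $\cP=\cP_1$ and $\cP^*=-\rho\partial_t-\dv(A^T\nabla)$. Denote by $\Pi u$ the function that equals $\int_{Y_n}u$ on each $Y_n$. Thus $\Pi$ is an orthogonal projection in $L^2(\R^{d+1})$.

\begin{lemma}\label{lemma-poincare}
Let $D$ be a cell, or the union of two cells with a common face. If $\cP u=f$ or $\cP^*u=f$ in the interior of $D$, then
$$
\inf_{a\in\R}\int_D|u-a|^2\le C\int_D\big(|\nabla u|^2+f^2\big).
$$
\end{lemma}

\begin{proof}
Write $D=D'\times J$. Choose a smooth $\zeta\ge0$, supported in the interior of $D'$, with $\int\rho\zeta\,dx=1$ and $\zeta+|\nabla\zeta|\le C$. Put $a(t)=\int\rho\zeta u\,dx$. The Poincar\'e inequality in $D'$ and the equation give
$$
\|u(\cdot,t)-a(t)\|_{L^2(D')}+|a'(t)|\le C\|\nabla u(\cdot,t)\|_{L^2(D')}+C\|f(\cdot,t)\|_{L^2(D')}.
$$
It remains to apply the Poincar\'e inequality to $a(t)$ on $J$.
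\end{proof}

\begin{lemma}\label{lemma-v}
There exist $\gamma=\gamma(d,\mu)>0$ and a solution of $\cP^*v+\Pi v=1_Y$ in $\R^{d+1}$ such that
\begin{equation}\label{v-decay}
\|v\|_{L^2(Y_n)}+\|\nabla v\|_{L^2(Y_n)}\le Ce^{-\gamma|n|}\qquad\text{for }n\in\Z^{d+1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal D=\{v\in L^2(\R;H^1(\R^d)):\cP^*v\in L^2\}$, with the graph norm. For $0\le\theta\le1$ put $\Pi_\theta=\theta\Pi+(1-\theta)I$. Suppose that $v\in\mathcal D$ and $\cP^*v+\Pi_\theta v=f$. Since $\Pi_\theta^2\le\Pi_\theta$, testing with $v$ gives
$$
\mu\|\nabla v\|_{L^2}^2+\|\Pi_\theta v\|_{L^2}^2\le\|f\|_{L^2}\|v\|_{L^2}.
$$
Since $\Pi=\Pi\Pi_\theta$, Lemma \ref{lemma-poincare} gives
$$
\|v\|_{L^2}\le C\big(\|\nabla v\|_{L^2}+\|\Pi_\theta v\|_{L^2}+\|f\|_{L^2}\big).
$$
Hence $\|v\|_{\mathcal D}\le C\|f\|_{L^2}$, uniformly in $\theta$. The map $\cP^*+I:\mathcal D\to L^2$ is invertible by standard parabolic theory. By the method of continuity, so is $\cP^*+\Pi$.

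Let $v=(\cP^*+\Pi)^{-1}1_Y$ and $w=\exp(2\gamma\min(|X|,R))$, where $0<\gamma\le1$. Because $|w-\Pi w|\le C\gamma w$,
$$
\int wv\,\Pi v=\int w|\Pi v|^2+\int(w-\Pi w)(v-\Pi v)\Pi v\ge\int w|\Pi v|^2-C\gamma\int wv^2.
$$
Testing the equation with $wv$ therefore yields
$$
\int w\big(|\nabla v|^2+|\Pi v|^2\big)\le C\gamma\int wv^2+C.
$$
On the other hand, Lemma \ref{lemma-poincare} gives $\int wv^2\le C\int w(|\nabla v|^2+|\Pi v|^2)+C$. For small $\gamma$ we conclude that $\int w(v^2+|\nabla v|^2)\le C$. Let $R\to\infty$.
\end{proof}

Define
\begin{equation}\label{Q}
q_n=\delta_{n0}-\int_{Y_n}v,\qquad QU(X)=\sum_{n\in\Z^{d+1}}q_nU(X+n).
\end{equation}
Then $|q_n|\le Ce^{-\gamma|n|}$ and $\cP^*v=\sum_nq_n1_{Y_n}$.

We identify the moments of $q$ by means of correctors. If $f$ and $F$ are periodic, belong to $L^2(Y)$, and $\int_Yf=0$, then $\cP\chi=f+\dv F$ has a periodic solution with $\chi,\nabla\chi\in L^2(Y)$. Indeed, on the spatial torus the time-one map of this equation preserves the condition $\int\rho\chi\,dx=0$, and it is a strict contraction of that subspace of $L^2(\rho\,dx)$. For $\xi\in\R^d$ let $\chi_\xi$ be a periodic solution of $\cP(\xi\cdot x+\chi_\xi)=0$. The homogenized matrix is given by $\widehat A\xi=\int_YA(\xi+\nabla\chi_\xi)$. Testing the cell problem with $\chi_\xi$ shows that
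\begin{equation}\label{Ahat}
\widehat A\xi\cdot\xi=\int_YA(\xi+\nabla\chi_\xi)\cdot(\xi+\nabla\chi_\xi)\ge\mu|\xi|^2.
\end{equation}

\begin{thm}\label{thm-lattice}
Suppose that $\cP u=f$ in $\R^{d+1}$, and that the $L^2(Y_n)$ norms of $u$, $\nabla u$ and $f$ grow at most polynomially in $n$. Then, for every $m\in\Z^{d+1}$,
\begin{equation}\label{lattice}
Q\Pi u=\int f(X)\,v(X-m)\,dX\qquad\text{on }Y_m.
\end{equation}
Moreover, for $\xi\in\R^d$,
\begin{equation}\label{moments}
\sum_nq_n=0,\qquad\sum_nq_n\,n'=0,\qquad\sum_nq_n(\xi\cdot n')^2=-2\widehat A\xi\cdot\xi.
\end{equation}
\end{thm}

\begin{proof}
By periodicity, $\cP^*v(\cdot-m)=\sum_nq_n1_{Y_{m+n}}$. Test the equation for $u$ with $\zeta(X/R)v(X-m)$, where $\zeta\in C_0^\infty$ equals $1$ near the origin. By \eqref{v-decay}, the terms containing derivatives of $\zeta$ tend to zero as $R\to\infty$. This proves \eqref{lattice}.

The choice $u=1$ gives $\sum q_n=0$, which by \eqref{Q} means that $\int v=1$. If $u=\xi\cdot x+\chi_\xi$, then $\Pi u$ equals $\xi\cdot n'$ plus a fixed constant on $Y_n$. This gives the second identity in \eqref{moments}. Finally,
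$$
\cP\big((\xi\cdot x)^2+2(\xi\cdot x)\chi_\xi\big)=-2\xi\cdot A(\xi+\nabla\chi_\xi)-2\dv(\chi_\xi A\xi).
$$
The right side is periodic with mean $-2\widehat A\xi\cdot\xi$. Hence there is a periodic $\widetilde\chi$ such that $u=(\xi\cdot x)^2+2(\xi\cdot x)\chi_\xi+\widetilde\chi$ satisfies $\cP u=-2\widehat A\xi\cdot\xi$. On $Y_n$ the function $\Pi u$ equals $(\xi\cdot n')^2$ plus an affine function of $n'$. The third identity follows from \eqref{lattice}, the first two identities, and $\int v=1$.
\end{proof}

\section{Carleman estimates in $\R^{d+1}$}

Let $\Phi(x,t)=\varphi(x)+g(t)$, where $\varphi\in C^4(\R^d)$ and $g\in C^2(\R)$. Let $\sigma(x)$ and $k(x)$ be positive $C^1$ functions and $b(x)$ a $C^1$ vector field. We assume that $\Phi$, $\log\sigma$ and $\log k$ are bounded; these bounds will not enter the estimates. For $\delta\in(0,1)$ we call the weight \emph{$\delta$-admissible} if, for all $(x,t)$,
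\begin{equation}\label{admissible}
\begin{gathered}
\nabla\varphi=\sigma b,\qquad|b|\le1,\qquad|\nabla^2\varphi-k\,b\otimes b|\le\delta k,\qquad k\le\delta\sigma^2,\\
|\nabla b|+|\nabla\log\sigma|+|\nabla\log k|\le\delta\sigma,\\
|\nabla^3\varphi|\le\delta k\sigma,\qquad|\nabla^4\varphi|+|g''|\le\delta k\sigma^2,\qquad|g'|\le\sigma^2.
\end{gathered}
\end{equation}
Thus $\sigma$ measures the slope of the weight, and $k$ its convexity in the direction of the gradient.

\begin{thm}\label{thm-interior}
There exists $\delta_0=\delta_0(d,\mu)>0$ with the following property. Let the weight be $\delta$-admissible, where $\delta\le\delta_0$, and let $\e\sigma\le\delta$ in $\R^d$. Suppose that $u\in L^2(\R;H^1(\R^d))$ and $\cP_\e u=f+\dv F$, with $f,F\in L^2(\R^{d+1})$. Then
\begin{equation}\label{interior}
\int k\sigma^2|b|^2e^{2\Phi}u^2\le C\sqrt\delta\int k\sigma^2e^{2\Phi}u^2+\frac C{\sqrt\delta}\int e^{2\Phi}\big(f^2+\sigma^2|F|^2\big).
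\end{equation}
\end{thm}

The substitution $(x,t)\to(\e x,\e^2t)$ multiplies $\sigma$, $k$, $f$, $F$ by $\e$, $\e^2$, $\e^2$, $\e$, respectively. It preserves \eqref{admissible} and \eqref{interior}. For the rest of this section we therefore assume that
$$
\e=1\qquad\text{and}\qquad\sigma\le\delta.
$$
Then $\Phi$, $\log\sigma$ and $\log k$ are Lipschitz in $\R^{d+1}$ with constant at most $2\delta$. So each product $w$ of powers of $k$, $\sigma$ and $e^\Phi$ used below satisfies
\begin{equation}\label{slow}
w(X+X')\le e^{C\delta|X'|}w(X).
\end{equation}
We write $O_n(a)$ for a quantity bounded by $C(1+|n|)^Ce^{C\delta|n|}a$, and $O_{m,n}(a)$ for the same with $|m|+|n|$ in place of $|n|$. Only finitely many constants $C$ occur in this way. Since $|q_n|\le Ce^{-\gamma|n|}$, we may choose $\delta_0$ so that in every instance
$$
\sum_n|q_n|\,O_n(a)\le Ca,\qquad\sum_{m,n}|q_m||q_n|\,O_{m,n}(a)\le Ca.
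$$

In the next three lemmas we take $F=0$ and use the notation
$$
U=\Pi u,\qquad G(X)=\sum_nq_n\,n'\,U(X+n),
$$
$$
I=\int k\sigma^2e^{2\Phi}u^2,\qquad D=\int e^{2\Phi}f^2,\qquad J=\int ke^{2\Phi}|b\cdot G|^2.
$$
By \eqref{moments}, $G$ is a discrete version of $-(\widehat A+\widehat A^T)\nabla U$.

\begin{lemma}\label{lemma-basic}
For $n\in\Z^{d+1}$ we have
\begin{align}
\int k\sigma^2e^{2\Phi}|U(\cdot+n)|^2&=O_n(I),\label{b-1}\\
\int ke^{2\Phi}|U(\cdot+n)-U|^2&=O_n(I+D),\label{b-2}\\
\int ke^{2\Phi}\big(|u-U|^2+|G|^2\big)&\le C(I+D),\label{b-3}\\
\int e^{2\Phi}|QU|^2&\le CD.\label{b-4}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{b-1} follows from \eqref{slow} and Jensen's inequality. The weight $w=ke^{2\Phi}$ satisfies $|\nabla w|\le C\sigma w$ and $|\partial_tw|\le2\sigma^2w$. Testing the equation with $wu$, and using $k\le\sigma^2\le1$, we obtain
$$
\int w\big(|\nabla u|^2+f^2\big)\le C\int w\big(\sigma^2u^2+\sigma^{-2}f^2\big)\le C(I+D).
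$$
Lemma \ref{lemma-poincare} and \eqref{slow} now give the bound for $u-U$ in \eqref{b-3}, as well as \eqref{b-2} for $|n|=1$. For general $n$ we join $0$ to $n$ by at most $C|n|$ unit steps. By \eqref{moments},
$$
G=\sum_nq_n\,n'\big(U(\cdot+n)-U\big),
$$
so the bound for $G$ follows from \eqref{b-2}. Finally, \eqref{lattice} and \eqref{v-decay} show that $|QU|\le C\sum_ne^{-\gamma|n|}\|f\|_{L^2(Y_{m+n})}$ on $Y_m$. With \eqref{slow} this gives \eqref{b-4}.
\end{proof}

\begin{lemma}\label{lemma-upper}
We have $J\le CD+C\delta I$.
\end{lemma}

\begin{proof}
The operator $Q_\Phi=e^\Phi Qe^{-\Phi}$ is bounded on $L^2(\R^{d+1})$. For $W=e^\Phi U$,
$$
Q_\Phi W(X)=e^{\Phi(X)}\sum_nq_nU(X+n),\quad
Q_\Phi^*W(X)=e^{-\Phi(X)}\sum_nq_ne^{2\Phi(X-n)}U(X-n).
$$
Expand the squares of both $L^2$ norms as sums over $(m,n)$. In the $(m,n)$ term of the second one, replace $X$ by $X+m+n$. This gives the identity
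\begin{equation}\label{commutator}
\|Q_\Phi W\|_{L^2}^2-\|Q_\Phi^*W\|_{L^2}^2
=\sum_{m,n}q_mq_n\int e^{2\Phi}\big(1-e^{-2\Delta_{mn}}\big)U(\cdot+m)\,U(\cdot+n),
\end{equation}
where
$$
\Delta_{mn}(X)=\Phi(X+m+n)-\Phi(X+m)-\Phi(X+n)+\Phi(X).
$$
The contribution of $g$ to $\Delta_{mn}$ is $O_{m,n}(\delta k\sigma^2)$. That of $\varphi$ is
$$
\int_0^1\!\!\int_0^1\nabla^2\varphi(x+rm'+sn')(m',n')\,dr\,ds.
$$
By Taylor's formula, \eqref{admissible} and \eqref{slow},
$$
\Delta_{mn}=\nabla^2\varphi(m',n')+\tfrac12\nabla^3\varphi(m',n',m'+n')+O_{m,n}(\delta k\sigma^2),
$$
with all functions on the right evaluated at $x$. In particular $\Delta_{mn}=O_{m,n}(k)$. Also $|\Delta_{mn}|\le4\delta|m|$, by the Lipschitz bound on $\Phi$. Hence
$$
\big|1-e^{-2\Delta_{mn}}-2\Delta_{mn}\big|\le2\Delta_{mn}^2e^{2|\Delta_{mn}|}=O_{m,n}(k^2)=O_{m,n}(\delta k\sigma^2).
$$
Insert these expansions in \eqref{commutator} and estimate the remainders by \eqref{b-1}. We find that
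$$
\int e^{2\Phi}|QU|^2\ge2\int e^{2\Phi}\nabla^2\varphi(G,G)
+2\sum_nq_n\int e^{2\Phi}\nabla^3\varphi(G,n',n')\,U(\cdot+n)-C\delta I.
$$
By \eqref{admissible} and \eqref{b-3}, the first term on the right is at least $2J-C\delta(I+D)$. Since $|\nabla^3\varphi|\le\delta k\sigma$, the Cauchy inequality, \eqref{b-1} and \eqref{b-3} bound the absolute value of the second term by $C\delta(I+D)$. The lemma now follows from \eqref{b-4}.
\end{proof}

\begin{lemma}\label{lemma-lower}
We have
$$
\int k\sigma^2|b|^2e^{2\Phi}U^2\le C\sqrt{IJ}+C\delta(I+D).
$$
\end{lemma}

\begin{proof}
Let $Z=k\sigma e^{2\Phi}b$. By the Cauchy inequality and \eqref{b-1},
\begin{equation}\label{l-1}
\int U\,Z\cdot G\le C\sqrt{IJ}.
\end{equation}
Since $\sum q_nn'=0$,
$$
2UG=\sum_nq_n\,n'\Big\{U(\cdot+n)^2-\big(U(\cdot+n)-U\big)^2\Big\}.
$$
Note that $|Z|\le\delta ke^{2\Phi}$. It follows from \eqref{b-2} and a change of variables that
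\begin{equation}\label{l-2}
2\int U\,Z\cdot G\ge\int U(X)^2\sum_nq_n\,n'\cdot Z(X-n)\,dX-C\delta(I+D).
\end{equation}
By \eqref{admissible} and \eqref{slow},
$$
\begin{aligned}
e^{2\Phi(X-n)-2\Phi(X)}&=1-2\sigma\,b\cdot n'+O_n(\sigma^2),\\
(k\sigma b)(x-n')&=k\sigma\big\{b+O_n(\delta\sigma)\big\},
\end{aligned}
$$
where the right sides are evaluated at $x$. As $\sigma\le\delta$, this gives
$$
Z(X-n)=k\sigma e^{2\Phi}\big\{b-2\sigma(b\cdot n')\,b+O_n(\delta\sigma)\big\}.
$$
Using \eqref{moments} and \eqref{Ahat}, we obtain
$$
\sum_nq_n\,n'\cdot Z(X-n)\ge k\sigma^2e^{2\Phi}\big\{4\widehat Ab\cdot b-C\delta\big\}
\ge k\sigma^2e^{2\Phi}\big\{4\mu|b|^2-C\delta\big\}.
$$
Combine this with \eqref{l-1}, \eqref{l-2} and \eqref{b-1}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-interior}]
Suppose first that $F=0$. By \eqref{b-3} and $\sigma\le\delta$,
$$
\int k\sigma^2e^{2\Phi}|u-U|^2\le C\delta^2(I+D).
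$$
Thus Lemma \ref{lemma-lower} holds with $u$ in place of $U$. By Lemma \ref{lemma-upper},
$$
\sqrt{IJ}\le\delta^{1/2}I+\delta^{-1/2}J\le C\delta^{1/2}I+C\delta^{-1/2}D,
$$
and \eqref{interior} follows.

For general $F$, let $z\in L^2(\R;H^1(\R^d))$ solve $\cP z+K\sigma^2z=\dv F$. Such a solution exists because $\inf\sigma>0$. Test the equation with $wz$, where $w=\sigma^2e^{2\Phi}$. Since $|\nabla w|\le C\sigma w$ and $|\partial_tw|\le2\sigma^2w$,
$$
\frac\mu2\int w|\nabla z|^2+(K-C)\int w\sigma^2z^2\le C\int w|F|^2.
$$
Fix $K=C+1$. Then
$$
\int k\sigma^2e^{2\Phi}z^2\le\int\sigma^4e^{2\Phi}z^2\le C\int\sigma^2e^{2\Phi}|F|^2.
$$
Now apply the first case to $u-z$, which satisfies $\cP(u-z)=f+K\sigma^2z$.
\end{proof}

\section{Carleman estimates in $\Omega\times\R$}

Let $\Omega$ be $C^{1,1}$ and fix a ball $\omega_0\Subset\omega$. There is a function $\psi\in C^{1,1}(\R^d)$ such that
\begin{equation}\label{psi}
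\psi>0\ \text{ in }\Omega,\qquad\psi=0\ \text{ on }\partial\Omega,\qquad|\nabla\psi|\ge c\ \text{ on }\overline\Omega\setminus\omega_0.
\end{equation}
This is the construction of \cite[Lemma 1.1]{FI}. One starts with a function that is positive in $\Omega$, equals the signed distance near $\partial\Omega$, and is constant for large $|x|$. A small perturbation on a compact subset of $\Omega$ leaves finitely many critical points in $\Omega$. These are moved into $\omega_0$ by a diffeomorphism equal to the identity near $\partial\Omega$. If $\Omega$ is smooth, $\psi$ can be taken smooth.

After multiplying by a constant, we have $|\psi|,|\nabla\psi|,|\nabla^2\psi|\le1$. In $\Omega$ the function $\psi$ is comparable to the distance to $\partial\Omega$. Sets such as $\{\psi>r\}$ are understood as subsets of $\Omega$. For $w\in H^1(\Omega)$ and $0<r\le r_0$,
\begin{align}
\int_\Omega w^2&\le Cr^2\int_\Omega|\nabla w|^2+C\int_{\{\psi>r\}}w^2,\label{layer-1}\\
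\int_{\{\psi\le r\}}w^2&\le Cr\|w\|_{L^2(\Omega)}\|w\|_{H^1(\Omega)}.\label{layer-2}
\end{align}
Both inequalities follow by integrating along vertical segments in coordinates where $\partial\Omega$ is a graph.

\begin{thm}\label{thm-global}
There exist a nonnegative $\varphi_0\in C^{1,1}(\overline\Omega)$ and constants $C_0\ge1$, $0<c_0\le1$, depending only on $d$, $\mu$, $\Omega$ and $\omega$, with the following property. Let
$$
C_0\le\tau\le c_0/\e,
$$
and let $g\in C^2(\R)$ be bounded, with $|g'|\le c_0\tau^2$ and $|g''|\le\tau^3$. Suppose that $u\in L^2(\R;V)$ is a weak solution of $\cP_\e u=f\in L^2(\Omega\times\R)$ with the boundary condition \eqref{BC}. Then
\begin{equation}\label{global}
\tau^3\iint_{\Omega\times\R}e^{2\tau\varphi_0+2g}u^2
\le C\iint_{\Omega\times\R}e^{2\tau\varphi_0+2g}f^2+C\tau^3\iint_{\omega\times\R}e^{2\tau\varphi_0+2g}u^2.
\end{equation}
\end{thm}

\begin{proof}
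\emph{Step 1. The weight.} Let $\beta\ge2$ and $\tau\ge\beta^2$. For $|r|\le1$ put
$$
p(r)=\frac\tau\beta\,e^{\beta(r+1)}+\beta\log\big(1+e^{\tau r/\beta}\big).
$$
With $S(z)=e^z/(1+e^z)$ we have
$$
p'=\tau e^{\beta(r+1)}+\tau S(\tau r/\beta),\qquad
p''=\beta\tau e^{\beta(r+1)}+\frac{\tau^2}\beta S'(\tau r/\beta).
$$
Note that $S'\le S\le1$, $|S''|\le S'$, $|S'''|\le S'$ and $\frac14e^{-|z|}\le S'(z)\le e^{-|z|}$. Since $\beta\le\tau/\beta$, it follows that
\begin{equation}\label{p}
\tau\le p'\le2e^{2\beta}\tau,\quad\frac\beta2\,p'\le p''\le\frac\tau\beta\,p',\quad
|p'''|\le\frac\tau\beta\,p'',\quad|p''''|\le\frac{\tau^2}{\beta^2}\,p''.
\end{equation}
Let $\psi_\tau$ be the convolution of $\psi$ with a nonnegative even mollifier of radius $\tau^{-1/2}$. Then $|\psi_\tau|,|\nabla\psi_\tau|,|\nabla^2\psi_\tau|\le1$, and
$$
|\psi_\tau-\psi|\le\tau^{-1},\quad|\nabla\psi_\tau-\nabla\psi|\le\tau^{-1/2},\quad
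|\nabla^3\psi_\tau|\le\frac{C\tau}\beta,\quad|\nabla^4\psi_\tau|\le\frac{C\tau^2}{\beta^2}.
$$
Define
$$
\varphi=p(\psi_\tau)-p(0),\qquad\sigma=p'(\psi_\tau),\qquad k=p''(\psi_\tau),\qquad b=\nabla\psi_\tau.
$$
By the chain rule and \eqref{p},
$$
|\nabla^2\varphi-k\,b\otimes b|\le\sigma\le\frac{2k}\beta,\qquad
|\nabla^3\varphi|\le\frac{Ck\tau}\beta,\qquad|\nabla^4\varphi|\le\frac{Ck\tau^2}{\beta^2}.
$$
Moreover $k/\sigma$, $|\nabla b|$, $|\nabla\log\sigma|$ and $|\nabla\log k|$ are at most $\tau/\beta\le\sigma/\beta$, and $k\sigma^2\ge\beta\tau^3$. Thus $\Phi=\varphi+g$ is $\delta$-admissible with $\delta=C/\beta$, where $C$ depends only on $d$.

For large $\beta$, \eqref{psi} gives $|b|\ge c$ on $\overline\Omega\setminus\omega_0$, with $c$ independent of $\beta$. Fix $\beta$ so large that $\delta\le\delta_0$ and that the factor $C\sqrt\delta$ in \eqref{interior} is at most $c^2/2$. From now on constants may depend on $\beta$. We require $2e^{2\beta}c_0\le\delta$, so that $\e\sigma\le\delta$. Put
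$$
\varphi_0=\psi+\beta^{-1}e^\beta\big(e^{\beta\psi}-1\big).
$$
In $\Omega$ we have $\psi\le\varphi_0\le C\psi$ and $k\ge c\tau^2e^{-\tau\psi}$. Consequently, in $\Omega$,
\begin{equation}\label{weight}
|\varphi-\tau\varphi_0|\le C,\qquad\tau^3\le k\sigma^2\le C\tau^4,\qquad k\sigma^2e^{2\varphi}\ge c\tau^4e^{\tau\psi}.
\end{equation}
On $\omega_0$, where $\psi\ge c$, we also have $k\sigma^2\le C\tau^3$.

\emph{Step 2. The cut-off.} With unmarked integrals over $\Omega\times\R$, set
$$
I=\iint k\sigma^2e^{2\Phi}u^2,\qquad
D=\iint e^{2\Phi}f^2+\tau^3\iint_{\omega\times\R}e^{2\Phi}u^2,
$$
$$
B=\iint e^{2g}\big(\tau^4u^2+\tau^2|\nabla u|^2\big).
$$
By \eqref{weight} it is enough to show that $I\le CD$. Choose $\eta(x)$ with $0\le\eta\le1$ and $|\nabla\eta|\le C\tau$, equal to $1$ on $\{\psi\ge2/\tau\}$ and to $0$ outside $\{\psi>1/\tau\}$. Then
$$
\cP_\e(\eta u)=\eta f-A^\e\nabla u\cdot\nabla\eta-\dv(uA^\e\nabla\eta)\qquad\text{in }\R^{d+1}.
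$$
Apply Theorem \ref{thm-interior} to $\eta u$. By the choice of $\beta$, the part of the first term on the right of \eqref{interior} that comes from outside $\omega_0$ is absorbed by the left side. On $\{\psi\le2/\tau\}$ we have $e^\varphi\le C$. So the terms containing $\nabla\eta$, and the part of $I$ coming from this layer, are bounded by $CB$. Therefore
\begin{equation}\label{g-1}
I\le CD+CB.
\end{equation}

\emph{Step 3. Absorption of $B$.} Test the equation with $e^{2g}u$. This is the only use of the boundary condition. Since $|g'|\le c_0\tau^2$ and $e^\varphi\ge c$ in $\Omega$, we get
\begin{equation}\label{g-2}
\tau^2\iint e^{2g}|\nabla u|^2\le Cc_0B+Cc_0^{-1}D.
\end{equation}
Next let $R\ge1$ and $\tau\ge R/r_0$. Use \eqref{layer-1} with $r=R/\tau$, and then the last inequality in \eqref{weight}:
\begin{equation}\label{g-3}
B\le CR^2\tau^2\iint e^{2g}|\nabla u|^2+Ce^{-R}I.
\end{equation}
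The constants in \eqref{g-1}--\eqref{g-3} are independent of $R$ and $c_0$. These three inequalities give
$$
B\le C\big(R^2c_0+e^{-R}\big)B+CR^2c_0^{-1}D.
$$
Choose $R$ large, then $c_0$ small, and finally $C_0=\max(\beta^2,R/r_0)$. We obtain $B\le CD$, and \eqref{g-1} gives $I\le CD$.
\end{proof}

\section{Proof of Theorem \ref{main-1}}

For a solution $u_\e$ of \eqref{IBVP}--\eqref{BC} with $f=0$, let
$$
N(t)=\Big(\int_\Omega\rho^\e\,|u_\e(x,t)|^2\,dx\Big)^{1/2}.
$$
This function is nonincreasing and comparable to $\|u_\e(\cdot,t)\|_{L^2(\Omega)}$.

\begin{lemma}\label{lemma-interpolation}
There exist $c_1>0$, $C_1\ge1$ and $K\ge C_1/c_1$ with the following property. If $0\le t_1<t_2\le T$, $\ell=t_2-t_1$ and $K(1+1/\ell)\le\tau\le c_0/\e$, then
\begin{equation}\label{interpolation}
N(t_2)\le e^{C_1\tau}\|u_\e\|_{L^2(\omega\times(t_1,t_2))}+e^{-c_1\ell\tau^2}N(t_1).
\end{equation}
\end{lemma}

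\begin{proof}
Fix $\theta\in C_0^\infty(0,1)$ equal to $1$ on $[\frac18,\frac78]$, and $g_0\in C_0^\infty(\frac18,\frac78)$ equal to $1$ on $[\frac14,\frac34]$, both with values in $[0,1]$. Put
$$
u=\theta\big((t-t_1)/\ell\big)\,u_\e,\qquad g(t)=2c_1\ell\tau^2g_0\big((t-t_1)/\ell\big).
$$
Take $K\ge C_0$. Since $1/\ell\le\tau$, the function $g$ satisfies the hypotheses of Theorem \ref{thm-global} if $c_1$ is small. The function $\cP_\e u$ is bounded by $C\ell^{-1}|u_\e|$ and is supported where $g=0$. Restrict the left side of \eqref{global} to the middle half of $(t_1,t_2)$ and use the monotonicity of $N$:
$$
\ell\,e^{4c_1\ell\tau^2}N(t_2)^2\le Ce^{C\tau}\Big\{\ell^{-1}N(t_1)^2+e^{4c_1\ell\tau^2}\|u_\e\|^2_{L^2(\omega\times(t_1,t_2))}\Big\}.
$$
Using $1/\ell\le\tau$ again, we find $C_1\geq 1$, independent of $K$, such that
$$
N(t_2)\le e^{C_1\tau}\Big\{\|u_\e\|_{L^2(\omega\times(t_1,t_2))}+e^{-2c_1\ell\tau^2}N(t_1)\Big\}.
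$$
If $K\ge C_1/c_1$, then $C_1\tau\le c_1\ell\tau^2$, and \eqref{interpolation} follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-1}]
Let $T_1=\min(T,1)$ and $M=\|u_\e\|_{L^2(\omega_T)}$. For $j\ge0$ put
$$
s_j=T-\tfrac12T_1+2^{-j-1}T_1,\qquad\ell_j=s_j-s_{j+1}=2^{-j-2}T_1,\qquad\tau_j=2K/\ell_j.
$$
Assume that $\e\le c_0T_1/(8K)$. Then there is a largest $j_*\ge0$ with $\tau_{j_*}\le c_0/\e$, and $\tau_{j_*}>c_0/(2\e)$. Let $a_j=e^{-2C_1\tau_j}N(s_j)$. Note that $c_1\ell_j\tau_j^2\ge2C_1\tau_j$ and $\tau_{j+1}=2\tau_j$. For $j<j_*$, Lemma \ref{lemma-interpolation} on $(s_{j+1},s_j)$ therefore gives
\begin{equation}\label{telescope}
a_j\le e^{-C_1\tau_j}M+a_{j+1}.
\end{equation}
For $j=j_*$ we apply the lemma on $(0,s_{j_*})$, which has length at least $T/2$:
$$
a_{j_*}\le e^{-C_1\tau_{j_*}}M+e^{-2C_1\tau_{j_*}}e^{-cT/\e^2}N(0).
$$
Add these inequalities and multiply by $e^{2C_1\tau_0}$. Since $s_0=T$, the result is
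$$
N(T)\le Ce^{C_1\tau_0}M+e^{-cT/\e^2}N(0).
$$
As $\tau_0=8K/T_1$, this proves (i).

Part (ii) follows by duality. For $z\in L^2(\Omega)$ let $w$ solve the adjoint problem $\cP_\e^*w=0$ in $\Omega\times(0,T)$, with $w(\cdot,T)=z$. After reversal of time this problem is of the form \eqref{IBVP}--\eqref{BC}, with a matrix that again satisfies \eqref{ellipticity} and \eqref{periodicity}. By (i),
$$
\Big|\int_\Omega\rho^\e h\,w(\cdot,0)\Big|\le C\|h\|_{L^2(\Omega)}\Big\{e^{C/T}\|w\|_{L^2(\omega_T)}+e^{-cT/\e^2}\|z\|_{L^2(\Omega)}\Big\}.
$$
The Hahn--Banach theorem provides $f\in L^2(\omega_T)$ and $r\in L^2(\Omega)$, with norms at most $Ce^{C/T}\|h\|_{L^2(\Omega)}$ and $Ce^{-cT/\e^2}\|h\|_{L^2(\Omega)}$ respectively, such that
$$
\int_\Omega\rho^\e h\,w(\cdot,0)+\iint_{\omega_T}fw=\int_\Omega rz\qquad\text{for all }z\in L^2(\Omega).
$$
If $u_\e$ is the solution with this control, the left side equals $\int_\Omega\rho^\e u_\e(\cdot,T)z$. Hence $\rho^\e u_\e(\cdot,T)=r$, which gives \eqref{control}.
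\end{proof}

\section{Proof of Theorems \ref{main-2} and \ref{main-3}}

From now on $A$ is symmetric and independent of time, and $H=H_\e$. Fix concentric balls $\omega_0\Subset\omega_1\Subset\omega_2\Subset\omega_3\Subset\omega$.

\begin{lemma}\label{lemma-wave}
For each $R\ge1$ there is $\theta\in(0,1)$, independent of $\e$ and $\Lambda$, with the following property. If $u\in E_\e(\Lambda)$ and $\|u\|_{L^2(\Omega)}=1$, then
$$
\|\cos(z\sqrt H)u\|_{L^2(\omega_3)}\le Ce^{2R\sqrt\Lambda}\|u\|^\theta_{L^2(\omega)}\qquad\text{for }z\in\mathbb C,\ |z|\le R.
$$
\end{lemma}

\begin{proof}
For real $s$ the operator $\cos(s\sqrt H)$ enlarges supports by a distance at most $|s|/\mu$. This finite speed of propagation holds for bounded measurable coefficients; see \cite{Sikora}. Hence there is $s_0\in(0,1)$ such that $\cos(s\sqrt H)u=\cos(s\sqrt H)(1_\omega u)$ on $\omega_3$ for $|s|\le s_0$. The entire $L^2(\omega_3)$-valued function $z\mapsto\cos(z\sqrt H)u$ is thus bounded by $C\|u\|_{L^2(\omega)}$ on $[-s_0,s_0]$, and by $Ce^{2R\sqrt\Lambda}$ for $|z|\le2R$. Apply the two-constants theorem in the slit disc $\{|z|<2R\}\setminus[-s_0,s_0]$.
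\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-2}]
Let $u\in E_\e(\Lambda)$ with $\|u\|_{L^2(\Omega)}=1$. Apply Lemma \ref{lemma-interpolation}, with $\omega_3$ in place of $\omega$, to $e^{-tH}u$ on $(0,\ell)$. We take $\ell=\Lambda^{-1/2}$ and $\tau=K_1\sqrt\Lambda$, where $K_1\ge2K$ and $c_1K_1^2\ge2$. This is allowed if $1\le\Lambda\le c\e^{-2}$. We have $N(\ell)\ge e^{-\sqrt\Lambda}N(0)$, while the last term in \eqref{interpolation} is at most $e^{-2\sqrt\Lambda}N(0)$. Absorbing that term, we get
\begin{equation}\label{s-1}
1\le Ce^{C_2\sqrt\Lambda}\sup_{0<t<\ell}\|e^{-tH}u\|_{L^2(\omega_3)}.
\end{equation}
In the formula
$$
e^{-tH}u=(4\pi t)^{-1/2}\int_\R e^{-s^2/(4t)}\cos(s\sqrt H)u\,ds,
$$
split the integral at $|s|=R$. By Lemma \ref{lemma-wave}, for $0<t<\ell$,
$$
\|e^{-tH}u\|_{L^2(\omega_3)}\le Ce^{2R\sqrt\Lambda}\|u\|^\theta_{L^2(\omega)}+Ce^{-R^2\sqrt\Lambda/4},
$$
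with $C$ independent of $R$. For a large fixed $R$, the last term contributes at most $1/2$ to the right side of \eqref{s-1}. This proves \eqref{spectral}.
\end{proof}

It remains to treat the frequencies above $c\e^{-2}$. We now assume the hypotheses of Theorem \ref{main-3} and allow constants to depend on $A$.

We use the classical elliptic Carleman estimate in the following form; see \cite[Chapter VIII]{Hormander} and \cite[Chapter I]{FI}. Let $\mathcal O\subset\R^d$ be bounded and open. Let $B$ be a smooth, real symmetric, uniformly elliptic matrix and $\zeta$ a smooth function, with $|\nabla\zeta|\ge c>0$ in $\mathcal O$. Then there are $\beta,C\ge1$ such that, for $\varphi=e^{\beta\zeta}$ and $\tau\ge C$,
\begin{equation}\label{classical}
\tau^{3/2}\|e^{\tau\varphi}w\|_{L^2}\le C\|e^{\tau\varphi}\dv(B\nabla w)\|_{L^2}
\end{equation}
for all $w\in H^2$ with compact support in $\mathcal O$. The proof consists of an integration by parts and pointwise inequalities. So $\beta$ and $C$ depend only on $d$, $c$, the ellipticity constant, and the $C^4(\mathcal O)$ norms of $B$ and $\zeta$. By summation, \eqref{classical} also holds for $\ell^2$-valued $w$. It absorbs a potential of size $\Lambda$ when $\tau\ge C\Lambda^{2/3}$; for this exponent in control theory see \cite{DZZ}.

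The structural hypothesis on $A$ enters only through the next lemma. In the plane this change of variables is familiar from periodic spectral theory \cite{KL}.

\begin{lemma}\label{lemma-conformal}
There exist a smooth diffeomorphism $\Psi$ of $\R^d$ with $\Psi(y)-y$ periodic, a smooth positive periodic function $\alpha$, and a constant positive definite matrix $A_0$, such that
$$
\frac{\nabla\Psi\,A\,(\nabla\Psi)^T}{\det\nabla\Psi}=(\alpha\circ\Psi)\,A_0.
$$
\end{lemma}

\begin{proof}
If $A=aI$, take $\Psi(y)=y$. If $d=2$, the metric $A^{-1}$ on the torus is conformal to a flat metric, by the uniformization theorem. The lift of this flat metric to $\R^2$ is isometric to the Euclidean plane. The isometry conjugates the integer translations to the translations of a lattice. Compose it with the linear map that takes the corresponding generators of that lattice to $e_1$ and $e_2$.
\end{proof}

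\begin{lemma}\label{lemma-high}
There exists $\e_0>0$ such that, for $0<\e\le\e_0$ and all $\Lambda\ge1$,
\begin{equation}\label{high}
\|u\|_{L^2(\Omega)}\le Ce^{C\Lambda^{3/4}}\|u\|_{L^2(\omega)}\qquad\text{for all }u\in E_\e(\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{main-2}, and since $E_\e(\Lambda)$ increases with $\Lambda$, we may assume that $\nu=\e^2\Lambda\ge1$. Let $\|u\|_{L^2(\Omega)}=1$. Consider the $\ell^2$-valued function
$$
\bu=(u_j)_{j\ge0},\qquad u_j=(2\Lambda)^{-j}H^ju.
$$
We have $\|u_j\|_{L^2(\Omega)}\le C2^{-j}$ and $\cL_\e u_j=2\Lambda\rho^\e u_{j+1}$. Thus $\bu\in H^2_{\rm loc}(\Omega)$, and
\begin{equation}\label{h-1}
|\cL_\e\bu|\le C\Lambda|\bu|\ \text{ a.e.},\qquad
\|\bu\|_{L^2(\Omega)}+\Lambda^{-1/2}\|\nabla\bu\|_{L^2(\Omega)}\le C.
\end{equation}
By \eqref{layer-2} there is $r=c\Lambda^{-1/2}\le\e/2$ such that
\begin{equation}\label{h-2}
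\|\bu\|_{L^2(\{\psi>2r\})}\ge1/2.
\end{equation}
Let $K_0=\sup|\Psi(y)-y|$ and $L=2K_0+3$. We take $\e_0$ so small that $\psi>(L+3)\e$ on $\omega_3$, and that the $K_0\e$-neighborhood of $\omega_2$ lies in $\omega_3$.

\emph{Step 1. From depth $r$ to depth $L\e$.} We claim that
\begin{equation}\label{h-3}
M_1:=\|\bu\|_{L^2(\{\psi>L\e\})}\ge e^{-C\nu^{2/3}}.
\end{equation}
Apply \eqref{classical} in the variable $y=x/\e$, with $B=A$ and $\zeta(y)=\psi(\e y)/\e$, on the part of $\e^{-1}\Omega$ where $0<\zeta<L+3$. The constants do not depend on $\e$. In the variable $x$ this reads
$$
\tau^{3/2}\|e^{\tau\varphi}w\|_{L^2}\le C\e^2\|e^{\tau\varphi}\cL_\e w\|_{L^2},\qquad\varphi=e^{\beta\psi/\e}.
$$
Take $w=\eta\bu$, where $\eta=1$ on $\{2r\le\psi\le(L+1)\e\}$, $\eta$ is supported in $\{r\le\psi\le(L+2)\e\}$, and $|\nabla\eta|^2+|\nabla^2\eta|\le C\Lambda$. Let $\tau=K_2\nu^{2/3}$, and let $\varphi_1$ be the value of $\varphi$ where $\psi=2r$. We estimate the cut-off terms by \eqref{h-1} on $\{\psi\le2r\}$, and by Caccioppoli's inequality on $\{\psi\ge(L+1)\e\}$. After division by $\nu$ we obtain
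$$
K_2^{3/2}\|e^{\tau\varphi}\eta\bu\|_{L^2}\le C\|e^{\tau\varphi}\eta\bu\|_{L^2}+Ce^{\tau\varphi_1}+Ce^{C\tau}M_1.
$$
By \eqref{h-2}, $\|e^{\tau\varphi}\eta\bu\|_{L^2}\ge e^{\tau\varphi_1}(\frac12-M_1)$. A large fixed $K_2$ now gives \eqref{h-3}.

\emph{Step 2. From depth $L\e$ to $\omega_3$.} Put
$$
\widetilde x=\e\Psi(x/\e),\qquad\bw(\widetilde x)=\alpha(\widetilde x/\e)^{1/2}\,\bu(x).
$$
Since $|\widetilde x-x|\le K_0\e$ and $|\nabla\psi|\le1$, the function $\bw$ is defined on $\{\psi>K_0\e\}$. By Lemma \ref{lemma-conformal}, the change of variables transforms $\cL_\e$ into $-\dv(\alpha(\cdot/\e)A_0\nabla)$, up to the Jacobian factor. Multiplication by $\alpha^{1/2}$ removes the first-order term and creates a potential bounded by $C\e^{-2}\le C\Lambda$. Thus \eqref{h-1} gives, on $\{\psi>K_0\e\}$,
$$
|\dv(A_0\nabla\bw)|\le C\Lambda|\bw|,\qquad\|\bw\|_{L^2}+\Lambda^{-1/2}\|\nabla\bw\|_{L^2}\le C.
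$$
By the choice of $L$, we also have $\|\bw\|_{L^2(\{\psi>(K_0+3)\e\})}\ge cM_1$.

Apply \eqref{classical} with $B=A_0$, $\zeta=\psi$, $\mathcal O=\Omega\setminus\overline\omega_0$ and $\tau=K_3\Lambda^{2/3}$ to $\eta\bw$. This time $\eta=1$ on $\{\psi\ge(K_0+2)\e\}\setminus\omega_1$, $\eta=0$ on $\{\psi\le(K_0+1)\e\}$ and near $\overline\omega_0$, and again $|\nabla\eta|^2+|\nabla^2\eta|\le C\Lambda$. Let $\varphi_2$ be the value of $\varphi=e^{\beta\psi}$ where $\psi=(K_0+2)\e$, and let $M_2=\|\bw\|_{L^2(\omega_2)}$. Arguing as in Step 1, for large $K_3$ we get
$$
\|e^{\tau\varphi}\eta\bw\|_{L^2}\le Ce^{\tau\varphi_2}+Ce^{C\tau}M_2.
$$
Since $\varphi\ge\varphi_2+\e$ on $\{\psi>(K_0+3)\e\}$, the left side is at least $e^{\tau\varphi_2+\tau\e}(cM_1-M_2)$. Hence
$$
cM_1\le Ce^{-\tau\e}+Ce^{C\tau}M_2,
$$
with constants independent of $K_3$. Now $\tau\e=K_3\e^{-1/3}\nu^{2/3}\ge K_3\nu^{2/3}$. In view of \eqref{h-3}, the first term on the right is absorbed for a large fixed $K_3$. Therefore
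\begin{equation}\label{h-4}
\|\bu\|_{L^2(\omega_3)}\ge cM_2\ge e^{-C\Lambda^{2/3}}.
\end{equation}

\emph{Step 3. From $\bu$ to $u$.} Up to sign, $H^ju$ is the derivative of order $2j$ of $\cos(z\sqrt H)u$ at $z=0$. By Lemma \ref{lemma-wave} with $R=1$ and Cauchy's estimates,
$$
\|u_j\|_{L^2(\omega_3)}\le C(2j)!\,e^{2\sqrt\Lambda}\|u\|^\theta_{L^2(\omega)}.
$$
Consequently, for every integer $n\ge1$,
$$
\|\bu\|_{L^2(\omega_3)}\le C(2n+1)!\,e^{2\sqrt\Lambda}\|u\|^\theta_{L^2(\omega)}+C2^{-n}.
$$
Choose $n\le C\Lambda^{2/3}$ so that the last term is at most half of the right side of \eqref{h-4}. Then
$$
\|u\|_{L^2(\omega)}\ge\exp\big(-C\Lambda^{2/3}\log(2+\Lambda)\big),
$$
which implies \eqref{high}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-3}]
Let $u_\e$ be a solution with $f=0$, and let $N(t)$, $M$ and $T_1$ be as in Section 5. Consider an interval $(t_1,t_2)\subset(0,T)$ of length $\ell\le1$. For $t$ in its second half, the component of $u_\e(\cdot,t)$ orthogonal to $E_\e(\Lambda)$ has norm at most $Ce^{-\Lambda\ell/2}N(t_1)$. Applying \eqref{high} to the other component, we find that
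$$
N(t_2)\le N(t)\le Ce^{C\Lambda^{3/4}}\Big\{\|u_\e(\cdot,t)\|_{L^2(\omega)}+e^{-\Lambda\ell/2}N(t_1)\Big\}.
$$
Average in $t$ and write $\tau=\Lambda^{3/4}$. There is $C_3\ge1$ such that, for $\tau\ge1/\ell$,
$$
N(t_2)\le e^{C_3\tau}\Big\{M+e^{-\ell\tau^{4/3}/2}N(t_1)\Big\}.
$$
For $\tau=(6C_3/\ell)^3$ the right side equals $e^{C_3\tau}M+e^{-2C_3\tau}N(t_1)$.

Now put $\ell_j=2^{-j/3}T_1/5$, $s_0=T$, $s_{j+1}=s_j-\ell_j$ and $\tau_j=(6C_3/\ell_j)^3$. Then $s_j>0$ and $\tau_{j+1}=2\tau_j$. So \eqref{telescope} holds for every $j\ge0$, with $C_3$ in place of $C_1$, and $a_j\to0$. Summing over $j$ gives
$$
N(T)\le Ce^{C/T^3}\|u_\e\|_{L^2(\omega_T)}.
$$
The duality argument in the proof of Theorem \ref{main-1}, now without the remainder $r$, yields \eqref{null}.
\end{proof}

\end{document}
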